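\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\npsi}[1]{\left\|#1\right\|_{\psi}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\begin{document}

\title[Strict convexity on oriented graphs]{Strict convexity for first- and last-passage percolation on oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82B43.}

\begin{abstract}
We study flat edges of the asymptotic shape for passage times on translation-invariant oriented graphs on $\Zd$, in any dimension $d\ge 2$.
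We prove that the shape function of last-passage percolation is strictly concave when the weights have a non-increasing density and a power tail of exponent larger than $d$.
For first-passage percolation with log-concave times, which includes the Richardson model, we prove that a flat edge forces the fluctuations to be smaller than any power of the distance along some sequence of points. Any polynomial lower bound on the fluctuations thus implies strict convexity.
\end{abstract}

\maketitle

When independent times are attached to the edges of a translation-invariant graph on $\Zd$, the time needed to reach a distant point $x$ is, to first order, a deterministic convex function $\mu(x)$. Garet and Marchand~\cite{GM} studied this function for oriented graphs, and related the unbounded directions of the convex set $\{\mu\le 1\}$ to percolation. Another question on this set is as old as the model: can its boundary contain a segment? It can when the times have a large atom at the bottom of their support, see Durrett--Liggett~\cite{DL} and Marchand~\cite{Marchand}. For continuous times, it is conjectured that it never does. Strict convexity, or a quantitative form of it, is a standing assumption in much of the theory of geodesics and of fluctuation exponents, see~\cite{ADH,NP}.

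In the plane, strict convexity is known for a few solvable models, starting with the work of Rost~\cite{Rost}, and it was obtained very recently for first-passage percolation with exponential times~\cite{OpenAI}. We know of no published example with independent identically distributed weights in dimension three or more.

We give such examples in every dimension: last-passage percolation has no flat edge when the weights have a non-increasing density and a regularly varying tail of exponent larger than $d$. This comes from a general principle, which also applies to the usual first-passage percolation on $\Zd$ with exponential or uniform times: \emph{a flat edge forces sub-polynomial fluctuations}. Convexity properties of the shape are usually assumed in order to bound fluctuations, and here the implication goes the other way.

We do not settle the conjecture for first-passage percolation. We reduce it, for log-concave times, to a polynomial lower bound on the fluctuations, which we do not prove. Power tails provide the required bound in the last-passage case.

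\section{The framework and the results}

We fix $d\ge 2$ and a finite set $\Dir\subset\Zd\backslash\{0\}$. There is an edge from $x$ to $y$ when $y-x\in\Dir$, and paths are always self-avoiding. Each edge $e$ has a time $t_e$, taken from a family of i.i.d.\ variables. This family is indexed by the edges, or by their end vertices, or, if $\Dir=-\Dir$, by the unoriented edges. We only use that distinct edges of a path carry distinct variables, and that paths with no common vertex share no variable. We consider two cases.

\begin{itemize}
\item[(F)] \emph{First passage.} The set $\Dir$ generates $\Zd$ as a semigroup, and the times are non-negative, with a log-concave density. We set $K=\Rd$.
\item[(L)] \emph{Last passage.} The set $\Dir$ is the canonical basis, and $t_{(x,y)}=-\omega_y$. The weights $\omega_y$ have a non-increasing density on some half-line $[a,+\infty)$, $a\ge 0$, which carries their law. Their tail $\Fb(s)=\P(\omega_0>s)$ is regularly varying with index $-\beta$, where $\beta>d$. We set $K=\R_+^d$.
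\end{itemize}

Let $T(x,y)$ be the infimum of the times of the paths from $x$ to $y$, and let $[x]$ be the coordinatewise integer part of $x\in\Rd$. In both cases, there is a finite, convex and positively homogeneous function $\mu$ on $K$ such that
$$\frac{T(0,[nx])}{n}\to\mu(x)\text{ in probability for }x\in K,\qquad \E T(0,x)\ge\mu(x)\text{ for }x\in K\cap\Zd.$$
See~\cite{ADH,GM} for case (F), and Martin~\cite{Martin} for case (L), where $-T$ is the last-passage time and $-\mu$ is the shape function. We say that there is a \emph{flat edge} if
\begin{equation}\label{eq:flat}
\mu(v_1+v_2)=\mu(v_1)+\mu(v_2)
\end{equation}
for some linearly independent vectors $v_1,v_2$ in the interior of $K$. In case (F), the absence of flat edges is the strict convexity of $\{\mu\le 1\}$.

\begin{theorem}\label{thm:L}
In case \textup{(L)}, for every $d\ge2$, there is no flat edge.
\end{theorem}

This applies for instance to every Pareto law of exponent $\beta>d$.

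\begin{theorem}\label{thm:F}
In case \textup{(F)}, assume that there is a flat edge. Then, for each $\epsilon>0$, there are infinitely many $x\in\Zd$ such that
$$\E\left[(T(0,x)-\mu(x))^2\right]\le |x|^{\epsilon}.$$
\end{theorem}

\begin{coro}\label{coro}
In case \textup{(F)}, assume that for some $\chi>0$ and all $x\in\Zd$ of large norm,
$$\mathrm{Var}\, T(0,x)+(\E T(0,x)-\mu(x))^2\ge |x|^{\chi}.$$
Then $\{\mu\le 1\}$ is strictly convex.
\end{coro}

\subsection*{Notation for the proofs}
From now on, we assume~\eqref{eq:flat}. Let $\ell$ be a linear form supporting $\mu$ at $v_1+v_2$. Then $\ell\le\mu$ on $K$ and $\ell(v_i)=\mu(v_i)$. The \emph{excess} of a path from $x$ to $y$ is its time minus $\ell(y-x)$, and its \emph{gain} is the opposite of its excess. We set
$$\tau(x,y)=T(x,y)-\ell(y-x).$$
Thus $\tau$ satisfies the triangle inequality, $\E\tau(x,y)\ge 0$, and $\tau(0,[nv_i])/n$ tends to $0$ in probability. The constants $c,C$ depend only on the model and on $\ell,v_1,v_2$. The constants $C_m$ may also depend on an integer $m$.

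In case (F), the density is bounded, so a first moment computation shows that for $s\ge 1$,
\begin{equation}\label{eq:length}
\P(\text{some path from $0$ with at least $Cs$ edges has time at most }s)\le 2^{-s}.
\end{equation}
Hence, in both cases, there is an optimal path $\gamma_i^n$ from $0$ to $[nv_i]$, and for some constant $\kappa$ it has at most $\kappa n$ edges with probability tending to $1$.

\section{Cells and their costs}

\subsection{Two consequences of concavity}
For a random variable $Y$, we set $\npsi{Y}=\inf\{g>0:\ \E e^{Y^+/g}\le 2\}$. This quantity is monotone and subadditive. If $\npsi{Y}\le g$, then $\P(Y\ge sg)\le 2e^{-s}$, and Jensen's inequality gives
\begin{equation}\label{eq:max}
\npsi{\max_{i\le k}Y_i}\le \log_2(2k)\max_{i\le k}\npsi{Y_i}.
\end{equation}
The next lemma is a form of Gr\"unbaum's inequality~\cite{Grunbaum}. See Paouris--Valettas~\cite{PV} for related uses of convexity.

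\begin{lemma}\label{lem:concave}
Let $x,y\in\Zd$ and $Y=\tau(x,y)$. Then $\P(Y\ge 0)\ge 1/e$. Moreover, if $\P(Y\ge g)\le e^{-2}$ for some $g>0$, then $\npsi{Y}\le 4g$.
\end{lemma}

\begin{proof}
We may assume that there is a path from $x$ to $y$. The times are concave functions of independent variables with a log-concave density. In case (L), this holds because the quantile function of the weights is convex. The passage time restricted to a box is thus a concave function of a log-concave vector. By Pr\'ekopa's theorem~\cite{Prekopa}, and letting the box grow, $\phi(s)=\log\P(Y\ge s)$ is concave.

Since $\P(e^{\phi(Y)}\le u)\le u$ for all $u\ge0$, we have $\E\phi(Y)\ge -1$. As $\E Y\ge0$, we get $\phi(0)\ge\phi(\E Y)\ge -1$. If $\phi(g)\le -2$, concavity gives $\phi(sg)\le s\phi(g)-(s-1)\phi(0)\le -s$ for $s\ge 1$, whence $\E e^{Y^+/4g}\le 1+e/3<2$.
\end{proof}

\subsection{Cells}
Let $\rho=\sqrt d+\max_{u\in\Dir}|u|$. A \emph{cell} is a compact convex set $B=-B$ that contains the Euclidean ball of radius $4\rho$ centered at $0$. We denote by $\|\cdot\|_B$ the associated norm. Steps and rounding errors have $B$-norm at most $1/4$. A cell may be very elongated, and no constant below depends on its shape.

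We denote by $\Lambda(B)$ a maximal subset of $\Zd$ that contains $0$ and whose points are at mutual $B$-distances larger than $1$. The sets $a+B$, $a\in\Lambda(B)$, cover $\Zd$. By comparing volumes, a translate of $rB$ contains at most $(2r+1)^d$ points of $\Lambda(B)$.

For $X,U\subset\Rd$, let
$$W(X,U)=\max\{\tau(x,x+u):\ x\in X\cap\Zd,\ u\in U\cap\Zd\}.$$
For $g\ge 1$ and $b\in\Zd$, we say that the cell $B$ \emph{has cost at most $g$, with offset $b$}, if
$$\npsi{W(B,b+B)}\le g.$$
The offset is there because the displacements $u$ and $-u$ are usually not both cheap. Every cell has a finite cost: take $b=0$ in case (F), and a large multiple of $(1,\dots,1)$ in case (L).

\begin{lemma}\label{lem:move}
Assume that $B$ has cost at most $g$, with offset $b$. Let $z,z'\in\Zd$, and let $k,r$ be positive integers. Then
\begin{equation}\label{eq:move}
\npsi{W(z+rB,\,2kb+kB)}\le Ckg\log(r+k),
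\end{equation}
and
\begin{equation}\label{eq:gain}
\P\big(\exists x\in z+kB,\ y\in z'+kB:\ \tau(x,y)\le -Ckg\log(2k)\big)\le 3/4.
\end{equation}
\end{lemma}

\begin{proof}
$\bullet$ Let $u\in kB\cap\Zd$. The points $[iu/2k]$, $0\le i\le 2k$, belong to $(k+1)B$, and their increments belong to $B$. So the variable in~\eqref{eq:move} is at most
$$\sum_{i=0}^{2k-1}W(z+ib+(r+k+1)B,\ b+B).$$
Each term is bounded by the maximum of at most $(C(r+k))^d$ translates of $W(B,b+B)$, and we conclude with~\eqref{eq:max}.

$\bullet$ For $x,y$ as in~\eqref{eq:gain},
$$\tau(z-2kb,z'+2kb)\le W(\{z-2kb\},2kb+kB)+\tau(x,y)+W(z'+kB,2kb+kB).$$
By~\eqref{eq:move}, the sum of the two terms $W$ is smaller than $Ckg\log(2k)$ with probability at least $9/10$, if $C$ is large. By Lemma~\ref{lem:concave}, the left-hand side is negative with probability at most $1-1/e$. Finally, $1-1/e+1/10<3/4$.
\end{proof}

\subsection{Counting along a path}
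We use the BK inequality for general product spaces~\cite{AGH}: the probability that several decreasing events occur on disjoint sets of variables is at most the product of their probabilities. The following estimate is the usual one for greedy lattice animals~\cite{CGGK}, written in the norm of a cell.

\begin{lemma}\label{lem:count}
There exists $\pi_0>0$ such that the following holds. Let $B$ be a cell. Let $\mathcal P$ be a translation-invariant property of finite paths, which depends only on the path and on its times, and is preserved when these times decrease. Assume that
$$\P(\text{some path starting in $B$ has property }\mathcal P)\le\pi\le\pi_0.$$
Then, outside an event of probability $n^22^{-\log^2n}$, for each $N\le n^2$, every path from $0$ that can be cut into $N$ parts of $B$-diameter at most $6$ has at most $CN\pi^{1/d}+\log^2n$ edge-disjoint subpaths with property $\mathcal P$.
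\end{lemma}

\begin{proof}
Fix $N$ and $k$. If there are $k$ such subpaths, their starting points, taken in order, lie in sets $a_1+B,\dots,a_k+B$ with $a_i\in\Lambda(B)$. With $a_0=0$, we have
$$\sum_{i=1}^k\|a_i-a_{i-1}\|_B\le S:=6N+8k.$$
Set $\theta=k/S$. The number of such sequences is at most
$$e^{\theta S}\Big(\sup_{a}\sum_{a'\in\Lambda(B)}e^{-\theta\|a'-a\|_B}\Big)^k\le (CS/k)^{dk}.$$
By the BK inequality, each of them is realized with probability at most $\pi^k$. The product is at most $2^{-k}$ as soon as $\pi\le\pi_0$ and $k\ge CN\pi^{1/d}$. It remains to sum over~$N$.
\end{proof}

\section{A flat edge makes large cells cheap}

\begin{theorem}\label{thm:cells}
Assume that there is a flat edge, and let $\epsilon>0$. For every large $V$, there exists a cell with volume at least $V$ and cost at most $V^{\epsilon}$.
\end{theorem}

Here is the idea. We cut the geodesics $\gamma_1^n$ and $\gamma_2^n$ each time they leave a cell. A piece is described by a bounded amount of information, so some piece with a small excess must exist with a probability bounded from below. Geodesics are almost straight at large scales, so this piece lies in a thin tube. Because of the flat edge, the cell is wide enough to contain many disjoint translates of the tube, and one of them is crossed with high probability. The displacement of the piece is then cheap, and we add it to the cell. Working with convex hulls of cheap increments is an idea of Alexander~\cite{Alexander}. The proof is cut into two lemmas and a proposition.

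\subsection{Geodesics are almost straight}
The \emph{chord} of a path is the segment that joins its endpoints. The next lemma is a square sum argument in the spirit of Jones~\cite{Jones}.

\begin{lemma}\label{lem:straight}
There is an infinite set $\mathcal N$ of integers with the following property. For each power of two $R$, there exists $L_R$ such that for each $L^*$ and all large $n\in\mathcal N$, the following holds with probability at least $1/2$. For $i=1,2$ and each power of two $L\in[L_R,L^*]$, in any family of edge-disjoint subpaths of $\gamma_i^n$, all but at most $Cn/(RL)$ stay within distance $CL/R$ of their chord.
\end{lemma}

\begin{proof}
Consider the sequence of steps of $\gamma_i^n$, completed with zeros. Let $f_j$ be the sequence obtained by averaging it on the dyadic blocks of length $2^j$, and let $q_j=\frac1n\sum_k|f_j(k)|^2$. By orthogonality, for $j\le j'$,
$$\frac1n\sum_k|f_j(k)-f_{j'}(k)|^2=q_j-q_{j'}.$$
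We work on the event that both paths have at most $\kappa n$ edges, where $q_j\le C$. Let $\bar q_j(n)$ be the expectation of $q_j$ on this event, summed over $i=1,2$. By a diagonal extraction, we find $\mathcal N$ along which $\bar q_j(n)$ has a limit $\bar q_j$ for each $j$. The sequence $(\bar q_j)$ is non-increasing, so there is $j_0$ such that $\bar q_{j_0}-\inf_j\bar q_j<R^{-8}/4$.

Set $L_R=R2^{j_0}$, and take $j_1\ge j_0$ with $2^{j_1}\ge RL^*$. By Markov's inequality, for large $n\in\mathcal N$, with probability at least $1/2$, both paths have at most $\kappa n$ edges and satisfy $q_{j_0}-q_{j_1}\le R^{-8}$.

Assume this, and write $L/R=2^j$ and $RL=2^{j'}$. The Cauchy--Schwarz inequality gives $\sum_k|f_j(k)-f_{j'}(k)|\le CnR^{-4}$. Call a dyadic block of length $RL$ \emph{bent} if it contributes more than $L/R$ to this sum. There are at most $Cn/(R^3L)$ bent blocks. In any other block, the position of the path is within $CL/R$ of an affine function of the number of steps.

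A subpath is therefore within $CL/R$ of its chord if it has less than $L/R$ edges, or if it is contained in a block that is not bent. In our family, at most $\kappa n/(RL)$ subpaths straddle two blocks, and each bent block contains at most $R^2$ subpaths with at least $L/R$ edges. The lemma follows.
\end{proof}

\subsection{Many pieces have a small excess}
Let $B$ be a cell. Along a path from $z_0=0$, let $z_{k+1}$ be the first vertex after $z_k$ such that $\|z_{k+1}-z_k\|_B>2$. The subpaths from $z_k$ to $z_{k+1}$ are the \emph{pieces}, and what is left at the end is the \emph{remainder}. A piece stays in $z_k+3B$. We denote by $N_i$ the number of pieces of $\gamma_i^n$. Note that
\begin{equation}\label{eq:Ni}
\|nv_i\|_B\le 3N_i+3,
\end{equation}
so that for a fixed $B$, the number $N_i$ grows at least linearly with $n$.

\begin{lemma}\label{lem:pieces}
For each $m\ge1$, there exists $\eta\in(0,1)$ with the following property. Let $B_0$ be a cell with cost at most $g$, and let $B$ be a cell with $B_0\subset B\subset 3^mB_0$. With probability tending to $1$ as $n\to\infty$, for $i=1,2$, at least $8\eta N_i$ pieces of $\gamma_i^n$ have excess at most $g$.
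\end{lemma}

\begin{proof}
Fix $\alpha'>\alpha>d$, with $\alpha'<\beta$ in case (L). Let $G$ be the largest gain of a path contained in $4B$.

$\bullet$ We first show that for $s\ge 1$,
\begin{equation}\label{eq:tail}
\P(G\ge sg)\le C_ms^{-\alpha}.
\end{equation}
By~\eqref{eq:gain}, applied to $B_0$ with $k=4\cdot3^m$, there is $\lambda=\lambda(m)\ge1$ such that $\P(G\ge\lambda g)\le 3/4$.

In case (F), no edge gains more than $C$. In case (L), the gain of an edge differs from its weight by at most $C$. If $J$ is the number of weights carried by the edges in $4B$, we thus have $1-(1-\Fb(\lambda g+C))^J\le 3/4$, whence $J\Fb(\lambda g+C)\le\log4$. By regular variation (Potter's bound), $\Fb(ux)\le Cu^{-\alpha'}\Fb(x)$ for $u,x\ge 1$. So, in both cases, for $u\ge1$, the probability that some edge in $4B$ gains more than $C_mug$ is at most $Cu^{-\alpha'}$.

If no edge does, a path with gain at least $sg$ contains at least $(s-\lambda)/(\lambda+C_mu)$ edge-disjoint subpaths with gain at least $\lambda g$. The BK inequality gives
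$$\P(G\ge sg)\le Cu^{-\alpha'}+(3/4)^{(s-\lambda)/(\lambda+C_mu)},$$
and we take $u=s^{\alpha/\alpha'}$.

$\bullet$ Fix $\zeta\in(d/\alpha,1)$. By~\eqref{eq:tail} and a union bound over the starting points, with probability tending to $1$, neither the pieces nor the remainder gain more than $n^{\zeta}g$. For each $j$ with $j_2\le j$ and $2^j\le n^{\zeta}$, we apply Lemma~\ref{lem:count} to the property of staying within $B$-distance $3$ of the starting point and gaining at least $2^jg$. Here $\pi=C_m2^{-j\alpha}$, and $j_2=j_2(m)$ is a large integer. With probability tending to $1$, the total gain of the pieces that gain at least $2^{j_2}g$ is at most
$$\sum_j2^{j+1}g\left(C_mN_i2^{-j\alpha/d}+\log^2n\right)\le \frac{N_ig}4+o(n),$$
provided that $j_2$ is large enough, since $\alpha>d$.

Let $N'$ be the number of pieces with excess at most $g$. The excess of $\gamma_i^n$ is then at least
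$$(N_i-N')g-2^{j_2}gN'-N_ig/4-o(n).$$
But this excess is $o(n)$ in probability. With~\eqref{eq:Ni}, we get $N'\ge2^{-j_2-2}N_i$ with probability tending to $1$.
\end{proof}

\subsection{One more cheap displacement}

\begin{prop}\label{prop:step}
For each $m\ge 1$, there exists $r_m$ with the following property. Let $B_0$ be a cell that contains the Euclidean ball of radius $r_m$ and has cost at most $g$, with offset $b$. Let $B$ be a cell with $B_0\subset B\subset3^mB_0$. Then there exists $y\in\Zd$ such that
$$2<\|y\|_B\le 3\qquad\text{and}\qquad\npsi{\tau(0,y+12b)}\le Cg,$$
where $C$ does not depend on $m$.
\end{prop}

\begin{proof}
1. We first choose the parameters, which all depend only on $m$ and on the model. Take $\eta$ from Lemma~\ref{lem:pieces}, and set
$$D=(10\cdot3^m+1)^d,\qquad p=(4D)^{-1/\eta},\qquad Q=\lceil3/p\rceil.$$
Let $\Pi$ be the plane spanned by $v_1$ and $v_2$. If $\|Lv_1\|_B\le4$ and $\|Lv_2\|_B\le 4$, then $\frac12B_0$ contains the disc of $\Pi$ with center $0$ and radius $c3^{-m}L$. With this constant $c$, which we may take smaller than $1$, we set $\delta=c3^{-m}/(6Q)$.

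We will then choose a large integer $M$ in Step 3, and a power of two $R$, large compared with $1/\delta$ and $M/\eta$, in Step 2. Finally, $r_m$ is such that
$$\frac{r_m}{\kappa\rho}\ge\max\left(L_R,\frac{4\rho}{\delta}\right).$$
We say that a power of two $L$ is \emph{admissible} if $L\ge r_m/(\kappa\rho)$ and $\|Lv_i\|_B\le 4$ for $i=1,2$. There are finitely many admissible values.

For $z,z'\in\Zd$ and a line $\Delta$, let $F_L(z,z',\Delta)$ be the event that some path from $z+2B_0$ to $z'+2B_0$ stays within distance $2\delta L$ of $\Delta$ and has excess at most $g$. In Steps 2 and 3, we prove that there are an admissible $L$, a line $\Delta$ and $z,z'\in\Zd$ such that
\begin{equation}\label{eq:likely}
2<\|z'-z\|_B\le3\qquad\text{and}\qquad\P(F_L(z,z',\Delta))\ge p.
\end{equation}

\medskip
2. Take a large $n\in\mathcal N$. With probability at least $1/3$, both geodesics have at most $\kappa n$ edges and the conclusions of Lemmas~\ref{lem:straight} and~\ref{lem:pieces} hold, where $L^*$ bounds the admissible values. We work on this event.

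Let $N=\max(N_1,N_2)$, let $\gamma$ be a geodesic that has $N$ pieces, and let $L$ be the power of two such that $L\le n/N<2L$. By~\eqref{eq:Ni}, $\|Lv_i\|_B\le 4$ for both values of $i$. Each piece has at least $2r_m/\rho$ edges, so $N\le\kappa\rho n/(2r_m)$ and $L\ge r_m/(\kappa\rho)$. Thus $L$ is admissible.

We gather the pieces of $\gamma$ in $\lfloor N/M\rfloor$ groups of $M$ consecutive pieces.
\begin{itemize}
\item By Lemma~\ref{lem:pieces}, at least $6\eta N/M$ groups contain at least $\eta M$ pieces with excess at most $g$.
\item Since $n<2LN$, at most $\eta N/M$ groups have more than $2\kappa ML/\eta$ edges.
\item By Lemma~\ref{lem:straight} and the choice of $R$, at most $\eta N/M$ groups go further than $\delta L$ from their chord.
\end{itemize}
So $\gamma$ has at least $\eta N/M$ edge-disjoint subpaths with the following property $\mathcal P_L$. The path has at most $2\kappa ML/\eta$ edges and stays within $\delta L$ of its chord. It is the concatenation of $M$ paths whose displacements have $B$-norm in $(2,3]$, and at least $\eta M$ of them have excess at most $g$.

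\medskip
3. Assume by contradiction that~\eqref{eq:likely} never holds. For an admissible $L$, let $B_L$ be the intersection of $B$ with the Euclidean ball of radius $L$. It is a cell. We bound the probability that a path with property $\mathcal P_L$ starts in $B_L$.

We round the two endpoints of such a path on a grid of mesh $\delta L/\sqrt d$. This gives a line $\Delta$, among at most $(CM/(\eta\delta))^{2d}$, such that the path stays within $2\delta L$ of $\Delta$. The endpoints of its $M$ parts lie in sets $a_0+B_0,\dots,a_M+B_0$, with $a_k\in\Lambda(B_0)$, and there are at most $D^{M+1}$ choices for $(a_0,\dots,a_M)$. There are at most $2^M$ choices for the set of indices $k$ of the parts with excess at most $g$.

For each of these indices, there is a path from $a_k+B_0$ to $a_{k+1}+B_0$ that stays within $2\delta L$ of $\Delta$ and has excess at most $g$. This event is contained in $F_L(z,z',\Delta)$ for any lattice points $z\in a_k+B_0$ and $z'\in a_{k+1}+B_0$. We only need to consider pairs $(a_k,a_{k+1})$ for which $z,z'$ can be chosen with $2<\|z'-z\|_B\le3$, and the event then has probability less than $p$. These events occur disjointly, so the probability we are bounding is at most
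$$\Big(\frac{CM}{\eta\delta}\Big)^{2d}D^{M+1}2^Mp^{\eta M}=D\Big(\frac{CM}{\eta\delta}\Big)^{2d}2^{-M}=:\pi.$$

By cutting its pieces further every $\lfloor L/\rho\rfloor$ steps, we cut $\gamma$ into at most $CN$ parts of $B_L$-diameter at most $6$. We apply Lemma~\ref{lem:count} to $B_L$ and $\mathcal P_L$, for each of the finitely many admissible values of $L$. With probability tending to $1$, $\gamma$ has at most $CN\pi^{1/d}+\log^2n$ edge-disjoint subpaths with property $\mathcal P_L$. We choose $M$ so large that $\pi\le\pi_0$ and $C\pi^{1/d}\le\eta/(2M)$. Since $N$ grows linearly with $n$, this contradicts Step~2.

\medskip
4. Let $L,\Delta,z,z'$ satisfy~\eqref{eq:likely}. As $\Pi$ has dimension two, it contains a unit vector $w$ orthogonal to $\Delta$. For $1\le j\le Q$, set $u_j=[6j\delta Lw]$. By the choice of $\delta$, we have $u_j\in B_0$. The lines $\Delta+u_j$ are at mutual distances at least $6\delta L-2\sqrt d>4\delta L$. The translates of $F_L(z,z',\Delta)$ by $u_1,\dots,u_Q$ are therefore independent, and one of them occurs with probability at least $1-e^{-3}$.

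In this case, there are $x\in z+3B_0$ and $x'\in z'+3B_0$ with $\tau(x,x')\le g$, and so
$$\tau(z-6b,z'+6b)\le W(\{z-6b\},6b+3B_0)+g+W(z'+3B_0,6b+3B_0).$$
By~\eqref{eq:move}, each of the two terms $W$ exceeds $Cg$ with probability at most $e^{-4}$. As $e^{-3}+2e^{-4}<e^{-2}$, Lemma~\ref{lem:concave} gives the result, with $y=z'-z$.
\end{proof}

\subsection{Growing the cell}

\begin{proof}[End of the proof of Theorem~\ref{thm:cells}]
Fix $m\ge 1$. Let $B_0$ be a cell that contains the ball of radius $r_m$ and has cost at most $g$, with offset $b$. For $i=1,\dots,m$, let $y_i$ be given by Proposition~\ref{prop:step} applied to $B_0$ and $B=B_{i-1}$, and let $B_i$ be the convex hull of $B_{i-1}\cup\{y_i,-y_i\}$. This is possible because $B_i\subset3B_{i-1}$. The cell $B_i$ contains the disjoint sets $B_{i-1}$ and $\frac34y_i+\frac14B_{i-1}$, so
\begin{equation}\label{eq:volume}
\vol(B_m)\ge(1+4^{-d})^m\,\vol(B_0).
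\end{equation}
We now show that $B_m$ has cost at most $Cm^3g$.

$\bullet$ Set $k=2m+1$. Every $u\in B_m$ can be written
\begin{equation}\label{eq:decomp}
u=\sum_{i=1}^mn_iy_i+u',\qquad n_i\in\Z,\quad|n_i|\le k,\quad u'\in kB_0.
\end{equation}
Indeed, a vector $v\in\lambda B_i$ is of the form $sy_i+v'$, with $|s|\le\lambda$ and $v'\in(\lambda-|s|)B_{i-1}$. Let $n_i$ be obtained by rounding $s$ towards $0$. Since $|s-n_i|\le\min(1,|s|)$,
$$\|v-n_iy_i\|_{B_{i-1}}\le\lambda-|s|+3|s-n_i|\le\lambda+2.$$
We get~\eqref{eq:decomp} by using this for $i=m,\dots,1$, starting from $\lambda=1$.

$\bullet$ Let $z\in\Zd$ and $r\ge1$. If $x\in a+B_0$ with $a\in\Lambda(B_0)$, we can go from $x$ to $x+y_i+16b$ through the points $a+2b$ and $a+y_i+14b$. The first and the last displacements belong to $2b+B_0$, and the middle one is $y_i+12b$. By Proposition~\ref{prop:step}, \eqref{eq:max} and~\eqref{eq:move},
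\begin{equation}\label{eq:slot}
\npsi{W(z+rB_0,\{y_i+16b\})}+\npsi{W(z+rB_0,\{16b\})}\le Cg\log(2r).
\end{equation}

$\bullet$ Set $b'=k\sum_iy_i+(32m+2)kb$. For $u\in B_m\cap\Zd$, written as in~\eqref{eq:decomp},
$$b'+u=\sum_{i=1}^m\big[(k+n_i)(y_i+16b)+(k-n_i)16b\big]+(2kb+u').$$
From any $x\in B_m\cap\Zd$, we thus reach $x+b'+u$ in $2km+1$ moves. For each $i$, we make $2k$ moves equal to $y_i+16b$ or to $16b$, and we end with a move in $2kb+kB_0$. Whatever $x$ and $u$ are, the position after $j\le 2km$ moves is in $16jb+rB_0$, where $r=(2km+1)3^m$. Summing the bounds~\eqref{eq:slot}, and using~\eqref{eq:move} for the last move, we obtain
$$\npsi{W(B_m,b'+B_m)}\le Ckmg\log(2r)\le Cm^3g.$$

$\bullet$ We start from the ball of radius $r_m$, which has a finite cost $g_0$, and we repeat this construction $j$ times. By~\eqref{eq:volume}, we get a cell with volume at least $(1+4^{-d})^{mj}$ and cost at most $(Cm^3)^jg_0$. It remains to choose $m$ such that $Cm^3<(1+4^{-d})^{m\epsilon/2}$, and to take the smallest $j$ such that $(1+4^{-d})^{mj}\ge V$.
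\end{proof}

\section{Back to the shape}

\subsection{Last-passage percolation}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
Assume that there is a flat edge, and fix $\epsilon<1/\beta$. For large $V$, let $B$ be a cell with volume at least $V$ and cost at most $V^{\epsilon}$. The set $\frac12B$ contains $[x]$ for each $x\in\frac14B$, so it contains at least $4^{-d}V$ lattice points. The edges that leave these points in the first coordinate direction stay in $B$ and carry distinct weights.

By~\eqref{eq:gain} with $k=1$, the probability that one of these weights exceeds $CV^{\epsilon}$ is at most $3/4$. Hence
$$\Fb(CV^{\epsilon})\le\frac{4^d\log4}{V}$$
for every large $V$. As $\Fb$ is regularly varying with index $-\beta$ and $\epsilon\beta<1$, this is a contradiction.
\end{proof}

\subsection{First-passage percolation}

\begin{proof}[Proof of Theorem~\ref{thm:F}]
Let $\epsilon>0$.

$\bullet$ For large $V$, take a cell $B$ with volume at least $V$ and cost at most $V^{\epsilon}$, with offset $b$. Its diameter is at least $cV^{1/d}$, so $b+B$ contains a lattice point $x$ with $|x|\ge cV^{1/d}$. We have $\npsi{\tau(0,x)}\le V^{\epsilon}\le C|x|^{d\epsilon}$, and therefore
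\begin{equation}\label{eq:upper}
\E\big[(\tau(0,x)^+)^2\big]\le C|x|^{2d\epsilon},\qquad0\le\mu(x)-\ell(x)\le\E\tau(0,x)\le C|x|^{d\epsilon}.
\end{equation}

$\bullet$ To control the negative part, take a second cell $B'$, with volume at least $|x|^{10d}$ and cost at most $|x|^{10d\epsilon}$. Let $s=C|x|^{10d\epsilon}$ be the threshold given by~\eqref{eq:gain} for $B'$ and $k=1$. If $\tau(0,x)\le-s$, then $T(0,x)\le C|x|$. By~\eqref{eq:length}, outside an event of probability $2^{-c|x|}$, the following event $A$ then occurs: some path from $0$ to $x$ with at most $C|x|$ edges has excess at most $-s$.

The diameter of $B'$ is at least $c|x|^{10}$. So $B'$ contains at least $c|x|^9$ lattice points $u$ for which the translates of $A$ by $u$ are independent. By~\eqref{eq:gain} with $z=0$ and $z'=x$, the union of these translates has probability at most $3/4$. Hence $\P(A)\le C|x|^{-9}$. Since $\tau(0,x)\ge-C|x|$, we obtain
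$$\E\big[(\tau(0,x)^-)^2\big]\le s^2+C|x|^2\big(|x|^{-9}+2^{-c|x|}\big).$$
With~\eqref{eq:upper}, this gives $\E[(T(0,x)-\mu(x))^2]\le C|x|^{20d\epsilon}$. As $\epsilon$ is arbitrary and $|x|$ tends to infinity with $V$, the theorem follows.
\end{proof}

Corollary~\ref{coro} is the contrapositive of Theorem~\ref{thm:F}. By~\eqref{eq:upper}, the directions of the points $x$ built above approach the cone $\{\mu=\ell\}$. To exclude a flat edge in a given face of the shape, it is thus enough to know the lower bound of Corollary~\ref{coro} in a conical neighborhood of this face.

\end{document}
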